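\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\CM{Cohen--Macaulay }
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cE{\mathcal E}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\Fp{\mathbb F_p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\height}{ht}

\begin{document}

\title{Smooth finite covers and plus closure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the higher cohomology of the structure sheaf of a smooth
projective variety of characteristic $p$ is killed by a finite cover which is
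again smooth. We also prove that every F--finite domain has a big
Cohen--Macaulay algebra which is a union of separable module--finite extensions
that remain regular over the regular locus. Extensions of this kind compute the
plus closure, and hence the tight closure, of parameter ideals.
\end{abstract}

\section{Introduction}
\label{intro}

Let $R$ be an excellent domain of characteristic $p$. M.~Hochster and C.~Huneke
proved that every relation on parameters of $R$ becomes trivial in some
module--finite extension, so that the absolute integral closure $R^+$ is a big
\CM algebra, \cite{HH1}. In geometric terms, the higher cohomology of the
structure sheaf of a projective variety is killed by pullback along a finite
surjection; B.~Bhatt extended this to proper morphisms in \cite{Bh1}. By a
theorem of K.~E.~Smith, module--finite extensions also account for the tight
closure of parameter ideals, \cite{Sm}.

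How well behaved can these extensions be? A.~K.~Singh showed that the extension
rings may be taken to be separable, \cite{Si}, and A.~Sannai and Singh that they
may be taken to be generically Galois, \cite{SS}. These constructions end by
passing to an irreducible component or to a normalization, and give no control
over singularities or flatness, even above the regular locus. One cannot in
general repair an extension by enlarging it, since there are complete normal
domains with no module--finite \CM extension, \cite{Bh2}. In particular, the
absolute integral closure of a regular ring need not be a union of module--finite
flat extensions.

We show that the extensions can nevertheless be chosen so that no new
singularities appear. If $X$ is a smooth projective variety of characteristic
$p$, there is a \emph{smooth} variety $Y$ and a finite surjection $Y\to X$ which
kills $H^i(X,\cO_X)$ for all $i\ge1$. The groups with $i\ge2$ are killed by a
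surjection that is both smooth in this sense and separable
(Corollary~\ref{smooth}). For an arbitrary projective scheme, a finite
\emph{flat} surjection suffices (Corollary~\ref{projective}). For an F--finite
domain $R$ we obtain a big \CM algebra which is a union of separable
module--finite normal domains, each regular over the regular locus of $R$
(Theorem~\ref{bigcm}). Thus an isolated singularity has a big \CM algebra that is
a union of isolated singularities. Extensions of the same kind compute the tight
closure of parameter ideals (Theorem~\ref{plus}). We do not know whether they
compute the plus closure of every ideal.

The equations we use are those of the equational lemmas of \cite{HH1,HL}. The new
observations are that, together with the linear relation they are meant to force,
these equations define a flat scheme, and that they take values in a bundle
positive enough for a Bertini argument. Perturbing a purely inseparable equation
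by linear terms is the idea of \cite{Si}, and the induction on supports in
Section~\ref{big} follows \cite{HL,BST}. Flat covers in degree one are classical.
In degree two a Frobenius--fixed class corresponds to a gerbe, and the closest
result we know is that of A.~Kresch and A.~Vistoli, who use general equations to
construct smooth finite flat covers of smooth Deligne--Mumford quotient stacks,
\cite{KV}. We know of no earlier smooth covers in higher degrees.

In Section~\ref{example} we write out the flat cover for the Fermat quartic
surface.

\section{Preliminaries}
\label{prelim}

All rings and schemes are Noetherian of prime characteristic $p$, except for the
big \CM algebras themselves. The letters $q$ and $Q$ denote powers of $p$, and $F$
is the Frobenius. If $V$ is a locally free sheaf and $q=p^e$, we put
$V^{(q)}=(F^e)^*V$. A local basis $e_1,\dots,e_r$ of $V$ gives a basis
$e_1^{(q)},\dots,e_r^{(q)}$ of $V^{(q)}$. A \emph{flat cover} is a finite flat
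surjective morphism. A morphism \emph{kills} a cohomology class if the pullback of
the class is zero.

A ring or scheme is \emph{F--finite} if $F$ is finite. Examples are varieties over
perfect fields, and complete local rings with perfect residue field. An F--finite
ring is excellent and of finite dimension, \cite{Ku}, and it is a homomorphic image
of a regular ring of finite dimension, \cite[Remark 13.6]{Ga}. Hence it has a
dualizing complex. On an F--finite scheme the sheaf $\Omega$ of differentials over
$\Fp$ is coherent. It is locally free on the regular locus, as one checks after
completion. For a local ring $(A,\mathfrak m,k)$ the map
$\mathfrak m/\mathfrak m^2\to\Omega_A\otimes k$ is injective,
\cite[Theorem 25.2]{Ma}. So on a connected regular F--finite scheme, the rank of
$\Omega$ is at least the dimension.

A \emph{parameter ideal} is an ideal of height $h$ generated by $h$ elements. For
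such an ideal $I$ in an excellent domain $R$, the tight closure $I^*$ equals the
plus closure $I^+=IR^+\cap R$, \cite{Sm}. A ring is \emph{F--rational} if its
parameter ideals are tightly closed. Regular rings are F--rational. An F--finite
F--rational ring is Cohen--Macaulay, and its localizations are F--rational,
\cite[Theorem 4.2]{HH2}.

\begin{definition}
Let $\cL$ be an invertible sheaf on $X$. A class $\eta\in H^i(X,\cL)$ is
\emph{integral} if for some $n\ge1$ and $q=p^n$ it satisfies an equation
\begin{equation}
F^n(\eta)=\sum_{l<n}c_l\,F^l(\eta),\qquad c_l\in\Gamma(X,\cL^{q-p^l}).
\label{integral}
\end{equation}
\end{definition}

Pullbacks of integral classes are integral. If $X$ is projective over a ring and
$\cL$ is semiample, for instance $\cL=\cO_X$, then every class is integral. Indeed,
$\bigoplus_{t\ge0}H^i(X,\cL^t)$ is then a finitely generated module over the
Noetherian ring $\bigoplus_{t\ge0}\Gamma(X,\cL^t)$, so the submodule generated by
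the $F^l(\eta)$ is finitely generated.

\section{Flat integral extensions}
\label{flat}

Let $V$ be a locally free sheaf of rank $r\ge1$ on $X$, and let $\tau:T\to X$ be a
torsor under $V$. A local basis $e_1,\dots,e_r$ of $V$ and a local section of
$\tau$ give fiber coordinates $v_1,\dots,v_r$ on $T$.

\begin{definition}
Let $q>1$. A global section $\sigma$ of $\tau^*V^{(q)}$ is \emph{monic} if locally
on $X$
$$
\sigma=\sum_{l=1}^r\,(v_l^q+g_l)\,e_l^{(q)},
$$
where the $g_l$ are polynomials of degree less than $q$ in $v_1,\dots,v_r$.
\end{definition}

This does not depend on the choices, since changing them alters
$\sum v_l^qe_l^{(q)}$ only by a term of degree zero.

\begin{lemma}
The zero scheme of a monic section is a flat cover of $X$ of degree $q^r$.
\label{monic}
\end{lemma}

\begin{proof}
Work over an affine open set $\Spec A$, and put $f_l=v_l^q+g_l$. Consider the
products $v^\alpha f^\beta$ with $\alpha,\beta\in\mathbb N^r$ and all $\alpha_l<q$.
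Their leading forms $v^{\alpha+q\beta}$ run once through all monomials, so they form
an $A$--basis of $A[v_1,\dots,v_r]$. Those with $\beta\ne0$ span the ideal
$(f_1,\dots,f_r)$. The quotient is therefore free on the $v^\alpha$.
\end{proof}

\begin{proposition}
Let $X$ be a scheme with an ample invertible sheaf, and let $\eta\in H^i(X,\cL)$ be
a nonzero integral class, where $i\ge1$. Then there is a locally free sheaf $V$ and
a $V$--torsor $\tau:T\to X$ such that $\tau$ kills $\eta$ and $T$ has a monic
section.

If $i\ge2$, or if $\cL$ is ample, then $V$ may be chosen to be a quotient of a
finite direct sum of copies of an ample invertible sheaf.
\label{torsor}
\end{proposition}

\begin{proof}
Choose an ample sheaf $\cA$ and sections $s_1,\dots,s_m$ of $\cA$ such that the open
sets $X_{s_j}$ are affine and cover $X$. As $\eta\ne0$, we have $i<m$. For
$J\subseteq\{1,\dots,m\}$ put $s_J=\prod_{j\in J}s_j$. Let $K^\bullet$ be the Koszul
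complex on $s_1,\dots,s_m$ tensored with $\cL$, so that
$$
K^t=\bigoplus_{|J|=t}\cL\otimes\cA^t,\qquad
(\partial a)_J=\sum_{j\in J}\pm\, s_j\,a_{J\setminus j}.
$$
The $s_j$ have no common zero, so $K^\bullet$ is locally split exact. With $q$ as in
\eqref{integral}, the complex $K^{\bullet(q)}$ is the Koszul complex on
$s_1^q,\dots,s_m^q$ tensored with $\cL^q$. Define $P:K^t\to K^{t(q)}$ by
$$
P(a)_J=a_J^q-\sum_{l<n}c_l\,s_J^{\,q-p^l}a_J^{p^l}.
$$
This map is additive, it commutes with $\partial$, and it makes sense after any base
change.

For $t\ge1$, a global section $a$ of $K^t$ gives the \v Cech $(t-1)$--cochain
$(a_J/s_J)$ of $\cL$, and a global section $b$ of $K^{t(q)}$ gives the cochain
$(b_J/s_J^q)$ of $\cL^q$. Under this correspondence $\partial$ becomes the \v Cech
differential and $P$ becomes $F^n-\sum c_lF^l$. Replacing $\cA$ by a high power
$\cA^N$ and each $s_j$ by $s_j^N$ allows us to clear the denominators in finitely
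many cochains, and in finitely many identities between them. By \eqref{integral} we
may therefore assume that $\eta$ is represented by $(a_J/s_J)$, where
$$
a\in\Gamma(X,K^{i+1}),\qquad \partial a=0,\qquad P(a)=\partial b
\quad\text{for some } b\in\Gamma(X,K^{i(q)}).
$$
If $i\ge2$, we may also assume that $\cL\otimes\cA^{i-1}$ is ample.

Let $V$ be the kernel of $\partial:K^i\to K^{i+1}$. It is locally free of rank
$\binom{m-1}{i-1}$. It is also a quotient of $K^{i-1}$, which is a direct sum of
copies of $\cL\otimes\cA^{i-1}$. This proves the last assertion.

Let $y$ be the tautological section on the total space of $K^i$, and let $T$ be the
closed subscheme defined by $\partial y=a$. Since $a$ is locally a boundary, $T$ is a
torsor under $V$. On $T$ the cocycle $(a_J/s_J)$ is the coboundary of $(y_J/s_J)$, so
$\tau$ kills $\eta$.

Now put $\sigma=P(y)-b$. On $T$ we have
$$
\partial\sigma=P(\partial y)-\partial b=P(a)-\partial b=0.
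$$
Since $K^\bullet$ is locally split, this says that $\sigma$ is a section of
$\tau^*V^{(q)}$. Locally write $y=y_0+\sum v_le_l$, where $\partial y_0=a$ and the
$e_l$ are a basis of $V$. The formula for $P$ shows that
$\sigma-\sum v_l^qe_l^{(q)}$ has degree less than $q$ in the $v_l$. As $V^{(q)}$ is
locally a direct summand of $K^{i(q)}$, the coordinates of this difference in the
basis $e_l^{(q)}$ also have degree less than $q$. Thus $\sigma$ is monic.
\end{proof}

The zero scheme of $\sigma$ lies in $T$, so Lemma~\ref{monic} gives:

\begin{theorem}
On a scheme with an ample invertible sheaf, every integral class of degree $i\ge1$
is killed by a flat cover.
\label{flatthm}
\end{theorem}

\begin{corollary}
Let $X$ be projective over a ring of characteristic $p$, and let $\cL$ be semiample.
Then a single flat cover of $X$ kills $H^i(X,\cL)$ for all $i\ge1$.
\label{projective}
\end{corollary}

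\begin{proof}
The groups are finitely generated modules, and all their elements are integral. Kill
the generators one after another.
\end{proof}

\section{Regular covers}
\label{regular}

The zero scheme of $\sigma$ is usually singular. We do not try to dominate it by a
regular scheme. Instead we move it inside $T$.

\begin{proposition}
Let $X$ be an F--finite scheme and $\Sigma\subseteq X$ a finite set of points. Let $V$
be a locally free sheaf of rank $r\ge1$ which is a quotient of a finite direct sum of
copies of an ample invertible sheaf $\cH$. Let $\tau:T\to X$ be a $V$--torsor with a
monic section. Then there is a flat cover $\pi:Y\to X$ such that
\begin{enumerate}
\item $\pi$ factors through $T$,
\item $\pi$ is \'etale over the points of $\Sigma$, and
\item $Y$ is regular at every point lying over a regular point of $X$.
\end{enumerate}
\label{bertini}
\end{proposition}

\begin{proof}
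Let $\sigma$ be a monic section of $\tau^*V^{(q)}$. Let $\cE\subseteq\tau_*\cO_T$ be
the locally free sheaf of functions of degree at most one in the fiber coordinates.
We view sections of $\cE\otimes V^{(Q)}$ as sections of $\tau^*V^{(Q)}$. In a local
basis of $V$ these are $r$--tuples of functions on $T$, which we differentiate
componentwise.

\smallskip
\emph{Step 1: linear perturbations.} The scheme $X$ is covered by finitely many affine
sets $X_s$, where $s$ is a section of a power of $\cH$. On each of them, $\Omega_X$ is
generated by the differentials of finitely many functions of the form $t/s^j$. Hence
there is an integer $c$ and a finite set $\mathcal T$ of sections of $\cH^c$ with the
following property: near each point, some $t_0\in\mathcal T$ does not vanish and the
$d(t/t_0)$, for $t\in\mathcal T$, generate $\Omega_X$.

Choose $Q>q$ so that $\cE\otimes\cH^{Q-c}$ is globally generated. Since $V^{(Q)}$ is a
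quotient of a direct sum of copies of $\cH^Q$, the sheaf
$\cE\otimes V^{(Q)}\otimes\cH^{-c}$ is generated by finitely many global sections
$\mu$. Let $\lambda_1,\dots,\lambda_N$ be the products $t\mu$ with $t\in\mathcal T$.
These generate $\cE\otimes V^{(Q)}$. We claim that for every point $z\in T$,
\begin{equation}
\text{the pairs } \bigl(\lambda_j(z),\,d\lambda_j(z)\bigr) \text{ span }\
k(z)^r\oplus\bigl(\Omega_T\otimes k(z)\bigr)^r.
\label{jets}
\end{equation}
Choose $t_0$ as above for $\tau(z)$. The sections $\nu=t_0\mu$ generate
$\cE\otimes V^{(Q)}$ near $\tau(z)$. If $u=t/t_0$, then the pair of $u\nu=t\mu$ minus
$u(z)$ times the pair of $\nu$ equals $(0,\nu(z)\,du)$. Such elements span
$0\oplus(\Omega_X\otimes k(z))^r$. Modulo this subspace, the pair of $\nu$ records the
value $\nu(z)$ and the coefficients of $v_1,\dots,v_r$ in $\nu$. These data identify
the fiber of $\cE\otimes V^{(Q)}$ over $k(z)$ with the quotient space, and
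\eqref{jets} follows.

\smallskip
\emph{Step 2: a family of flat covers.} Let $\sigma'$ be the Frobenius pullback of
$\sigma$ to a section of $\tau^*V^{(Q)}$. Its components are $(v_l^q+g_l)^{Q/q}$, so it
is monic and $d\sigma'=0$. Put $\mathbb A=\Spec\Fp[w_1,\dots,w_N]$, and let
$\mathcal Y\subseteq T\times\mathbb A$ be the zero scheme of
$$
\sigma'-\sum_{j=1}^N w_j\lambda_j.
$$
This section is monic, so $\mathcal Y$ is a flat cover of $X\times\mathbb A$ by
Lemma~\ref{monic}.

\smallskip
\emph{Step 3: the bad loci.} Let $U$ be a connected component of the regular locus of
$X$, and let $n\ge\dim U$ be the rank of $\Omega_U$. Over $U$ the sheaf $\Omega_T$ is
locally free of rank $r+n$, so $\sum w_j\,d\lambda_j$ is locally an $r\times(r+n)$
matrix. Let $Z_U$ be the closed subset of $\mathcal Y|_U$ on which this matrix has rank
less than $r$.

Fix $z\in\tau^{-1}(U)$. By \eqref{jets}, the map
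$$
w\longmapsto\Bigl(\sigma'(z)-\sum w_j\lambda_j(z),\ \sum w_j\,d\lambda_j(z)\Bigr)
$$
is a surjective affine--linear map of affine spaces over $k(z)$. The matrices of rank
less than $r$ have codimension $n+1$. So the fiber of $Z_U$ over $z$ has dimension at
most $N-r-(n+1)$, and consequently
$$
\dim Z_U\le(\dim U+r)+N-r-(n+1)\le N-1.
$$

For $x\in\Sigma$, the coefficients of $v_1,\dots,v_r$ in $\sum w_j\lambda_j$ form an
$r\times r$ matrix over $k(x)[w_1,\dots,w_N]$. Its determinant is not zero, because the
$\lambda_j$ generate $\cE\otimes V^{(Q)}$. Let $Z_x\subseteq\mathbb A_{k(x)}$ be the
zero set of the determinant. Then $\dim Z_x\le N-1$.

\smallskip
\emph{Step 4: specialization.} Let $Z$ be the disjoint union of the finitely many $Z_U$
and $Z_x$. It is Noetherian of dimension at most $N-1$, and it maps to $\mathbb A$. At
most one monic irreducible polynomial in $\Fp[w_1]$ vanishes at any given generic point
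of $Z$. So there is an irreducible $f_1(w_1)$ vanishing at none of them, and its zero
set in $Z$ has dimension at most $N-2$. Continuing, we find irreducible polynomials
$f_j(w_j)$, for $1\le j\le N$, with no common zero on $Z$.

The ring $\kappa=\Fp[w_1,\dots,w_N]/(f_1,\dots,f_N)$ is a nonzero \'etale
$\Fp$--algebra. Put $Y=\mathcal Y\times_{\mathbb A}\Spec\kappa$. This is a flat cover of
$X$ which factors through $T$. It is defined in $T\times\Spec\kappa$ by $r$ equations,
and $dw_j=0$ on this scheme.

Since $\Spec\kappa$ avoids the image of $Z_x$, the Jacobian criterion gives (2). Over
$U$ the scheme $T\times\Spec\kappa$ is regular. Since $Y$ avoids $Z_U$, the $r$
equations have linearly independent differentials at each point of $Y$ over $U$. They
are therefore part of a regular system of parameters there, which gives (3).
\end{proof}

Together with Proposition~\ref{torsor}, this proves the main result of the section.

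\begin{theorem}
Let $X$ be an F--finite scheme with an ample invertible sheaf, and let
$\eta\in H^i(X,\cL)$ be an integral class. Assume that $i\ge2$, or that $i=1$ and $\cL$
is ample. Then $\eta$ is killed by a flat cover $Y\to X$ such that $Y$ is regular over
the regular locus of $X$. The cover may be chosen \'etale over any given finite set of
points.
\label{main}
\end{theorem}

On a quasi--affine scheme $\cO_X$ is ample, so there the theorem applies to integral
classes in $H^i(X,\cO_X)$ for every $i\ge1$.

\begin{corollary}
Let $X$ be a smooth projective variety over an algebraically closed field of
characteristic $p$.
\begin{enumerate}
\item Let $i\ge2$. Suppose that $\cL$ is semiample, or that $\cL^{-1}$ is ample and
$i<\dim X$. Then $H^i(X,\cL)$ is killed by a finite separable surjection $Y\to X$,
where $Y$ is a smooth projective variety.
\item There is a finite surjection $Y\to X$, where $Y$ is a smooth projective variety,
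which kills $H^i(X,\cO_X)$ and the de Rham cohomology $H^i_{\mathrm{dR}}(X)$ for all
$i\ge1$.
\end{enumerate}
\label{smooth}
\end{corollary}

\begin{proof}
(1) All the classes are integral. In the second case this holds because
$H^i(X,\cL^q)=0$ for large $q$, by Serre duality and vanishing. Apply
Theorem~\ref{main} to the elements of a basis one after another. At each step require
the cover to be \'etale over the generic point, and keep one connected component.

(2) The space $H^1(X,\cO_X)$ is spanned by classes fixed by $F$ and classes killed by a
power of $F$. The former are killed by \'etale Artin--Schreier covers and the latter by
an iterate of Frobenius, and both preserve smoothness. Combining this with (1), we get
$\pi:Y\to X$ killing $H^i(X,\cO_X)$ for all $i\ge1$.

Frobenius annihilates differential forms of positive degree, so its action on
$H^i_{\mathrm{dR}}(Y)$ factors through the natural map
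$H^i_{\mathrm{dR}}(Y)\to H^i(Y,\cO_Y)$. Hence $\pi\circ F$ also kills
$H^i_{\mathrm{dR}}(X)$.
\end{proof}

\begin{remark}
Separability cannot be required in (2). On a smooth projective variety, the kernel of
$F$ on $H^1(X,\cO_X)$ is functorially the space of locally exact $1$--forms, and a
separable surjection is injective on $1$--forms. So no such cover kills $H^1$ of a
supersingular elliptic curve. This is the geometric form of the graded example in
\cite[\S3]{Si}.
\end{remark}

Proposition~\ref{bertini} also sharpens the theorem of \cite{Si} on Frobenius closure.
The next statement applies, for example, to every ideal primary to the maximal ideal of
a normal isolated singularity.

\begin{corollary}
Let $R$ be an F--finite normal domain, and $I$ an ideal such that $V(I)$ is contained in
the singular locus. If $z^q\in I^{[q]}$ for some $q$, then $z\in IS$ for a separable
module--finite normal extension domain $S$ which is regular over the regular locus of
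$R$.
\end{corollary}

\begin{proof}
We may assume that $I=(x_1,\dots,x_n)$ is proper, so that $\height I\ge2$, and that
$z^q=\sum a_jx_j^q$ with $q>1$. On $X=\Spec R\setminus V(I)$ the equation
$\sum x_ju_j=z$ defines a torsor $T$ under the bundle of syzygies of the $x_j$. This
bundle is globally generated, and $(u_j^q-a_j)_j$ is a monic section.

Take a flat cover as in Proposition~\ref{bertini}, \'etale over the generic point, and
let $S$ be the normalization of $R$ in the function field of one of its components. The
$u_j$ are regular on $\Spec S\setminus V(IS)$. Since $\height IS\ge2$, they lie in $S$.
\end{proof}

\section{Big Cohen--Macaulay algebras and plus closure}
\label{big}

Throughout this section $R$ is an F--finite domain with fraction field $\mathcal K$. We
let $W\subseteq\Spec R$ be the regular locus, the F--rational locus, or the \CM locus of
$R$. In each case $W$ is stable under generization, contains the regular locus, and is
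contained in the \CM locus.

\begin{definition}
An extension ring $S$ of $R$ is \emph{admissible} if
\begin{enumerate}
\item $S$ is module--finite and torsion--free over $R$, and $S\otimes_R\mathcal K$ is a
product of separable field extensions of $\mathcal K$;
\item $S_\fp$ is flat over $R_\fp$ for all $\fp\in W$;
\item $S_\fp$ is regular whenever $R_\fp$ is regular.
\end{enumerate}
\end{definition}

All localizations and local cohomology modules below are taken at primes of $R$.

\begin{lemma}
Let $S$ be admissible and $\fp\notin W$. Let $N\subseteq H^i_\fp(S_\fp)$ be a finitely
generated $R_\fp$--submodule which is stable under Frobenius. Then $N$ maps to zero in
$H^i_\fp(S'_\fp)$ for some admissible $S'\supseteq S$.
\label{local}
\end{lemma}

\begin{proof}
By induction on the number of generators, it suffices to kill one element $\eta\in N$.
We may multiply $\eta$ by elements of $R\setminus\fp$, and so assume that it is the
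image of a class in $H^i_\fp(S)$, again denoted $\eta$. Since $N$ is Noetherian,
$F^n(\eta)$ is an $R_\fp$--linear combination of $\eta,\dots,F^{n-1}(\eta)$ in
$H^i_\fp(S_\fp)$, for some $n\ge1$. Multiplying $\eta$ by an element outside $\fp$
clears the denominators. A second such multiplication makes the equation hold before
localization. Thus we may assume that
$$
F^n(\eta)=\sum_{l<n}c_lF^l(\eta)\quad\text{in } H^i_\fp(S),\qquad c_l\in R.
$$

Put $X=\Spec S\setminus V(\fp S)$. It contains every point lying over $W$. As
$\fp\ne0$ and $S$ is torsion--free, we have $S\subseteq\Gamma(X,\cO_X)$. In particular
there is nothing to prove if $i=0$.

If $i=1$, then $\eta$ is represented by an element $f\in\Gamma(X,\cO_X)$, and the
equation above shows that $f$ is integral over $S$. The ring $S'=S[f]$ agrees with $S$
away from $V(\fp)$. So it is admissible, and it kills $\eta$.

If $i\ge2$, then $\eta$ is an integral class in $H^i_\fp(S)=H^{i-1}(X,\cO_X)$, and $X$ is
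quasi--affine. By Theorem~\ref{main}, it is killed by a flat cover $Y\to X$ which is
\'etale over the generic points and regular over the regular locus. By Zariski's main
theorem, there is a module--finite $S$--algebra $S'\subseteq\Gamma(Y,\cO_Y)$ with
$\Spec S'\setminus V(\fp S')=Y$. Since $Y$ is faithfully flat over $X$, the ring $S'$
contains $S$ and is torsion--free over $R$. It is therefore admissible, and $\eta$
vanishes in $H^i_\fp(S')=H^{i-1}(Y,\cO_Y)$.
\end{proof}

Fix a dualizing complex $\omega^\bullet$ of $R$, shifted so that
$\omega^\bullet\otimes\mathcal K$ is in degree zero. Let $M$ be a finitely generated
$R$--module and $\fp$ a prime of height $h$. By local duality, the Matlis dual of
$\Ext^j_R(M,\omega^\bullet)_\fp$ is $H^{h-j}_\fp(M_\fp)$. So a quotient $D$ of
$\Ext^j_R(M,\omega^\bullet)$ determines, for each $\fp$, a submodule
$D_\fp^\vee\subseteq H^{h-j}_\fp(M_\fp)$.

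\begin{lemma}
Let $S$ be admissible, and let $D$ be a quotient of $\Ext^j_R(S,\omega^\bullet)$ whose
support is disjoint from $W$. Suppose that every $D_\fp^\vee$ is stable under Frobenius.
Then there is an admissible $S'\supseteq S$ which kills $D_\fp^\vee$ for every prime
$\fp$.
\label{global}
\end{lemma}

\begin{proof}
For an admissible $S'\supseteq S$, let $D(S')$ be the image of
$\Ext^j_R(S',\omega^\bullet)$ in $D$. If $\fp$ has height $h$, the Matlis dual of
$D(S')_\fp$ is the image of $D_\fp^\vee$ in $H^{h-j}_\fp(S'_\fp)$.

Choose $S'$ so that the support of $D(S')$ is minimal. Suppose that this support is not
empty, and let $\fp$ be a minimal prime in it. Then $\fp\notin W$, and the image of
$D_\fp^\vee$ has finite length and is stable under Frobenius. By Lemma~\ref{local}, it
is killed by an admissible $S''\supseteq S'$. Now $D(S'')\subseteq D(S')$ and
$D(S'')_\fp=0$, contradicting minimality.
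\end{proof}

\begin{theorem}
Let $R$ be an F--finite domain. Every admissible extension $S_0$ is the first term of a
chain $S_0\subseteq S_1\subseteq\cdots$ of admissible extensions whose union $B$ has the
following property: for each prime $\fp$, the ring $B_\fp$ is a balanced big \CM algebra
for $R_\fp$.

If $W$ is the regular locus and $S_0$ is a domain, then the $S_n$ with $n\ge1$ may be
chosen to be normal domains.
\label{bigcm}
\end{theorem}

\begin{proof}
Suppose that $S_n$ has been constructed. For $\fp\in W$ the module $(S_n)_\fp$ is free
over a \CM ring. Hence, for $j>0$, the support of $\Ext^j_R(S_n,\omega^\bullet)$ is
disjoint from $W$. Apply Lemma~\ref{global} successively to these finitely many nonzero
modules; at each stage, use the full $\Ext^j$ module of the current extension. We obtain
an admissible $S_{n+1}\supseteq S_n$ which kills $H^i_\fp((S_n)_\fp)$ for all $\fp$ and
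all $i<\height\fp$.

Suppose that $W$ is the regular locus and that $S_n$ is a domain. Replace $S_{n+1}$ by
the normalization of its quotient by a minimal prime. The new ring is module--finite by
excellence, and it contains $S_n$. Over a regular point of $R$ it is a direct factor of
the old ring, so it is again admissible.

In the limit,
\begin{equation}
H^i_\fq(B_\fq)=0\qquad\text{for all primes }\fq\text{ and all } i<\height\fq.
\label{vanish}
\end{equation}
Let $x_1,\dots,x_j$ be part of a system of parameters for $R_\fp$, and suppose
inductively that it is a regular sequence on $B_\fp$. By \eqref{vanish} and the long
exact sequences of local cohomology, the module
$H^0_\fq\bigl(B_\fq/(x_1,\dots,x_j)B_\fq\bigr)$ vanishes for every prime
$\fq\subseteq\fp$ of height greater than $j$. Consequently
\begin{equation}
\text{every associated prime of } B_\fp/(x_1,\dots,x_j)B_\fp\text{ has height } j.
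\label{unmixed}
\end{equation}
Since $R_\fp$ is a catenary domain, a further parameter $x_{j+1}$ lies in none of these
primes, and the induction continues. Finally $\fp B_\fp\ne B_\fp$, because $B$ is
integral over $R$.
\end{proof}

In particular, let $R$ be an F--finite complete local domain with an isolated
singularity. Then $R$ has a big \CM algebra which is a union of separable module--finite
extensions, each a complete normal local domain with at most an isolated singularity.

\begin{theorem}
Let $R$ be an F--finite domain, and let $W$ be its regular locus or its F--rational
locus. If $I$ is a parameter ideal and $z\in I^*=I^+$, then $z\in IS$ for some admissible
extension $S$. In particular, $S$ may be taken to be a separable module--finite normal
domain which is regular over the regular locus of $R$.
\label{plus}
\end{theorem}

\begin{proof}
Write $I=(x_1,\dots,x_h)$ with $h=\height I$. Choose a module--finite extension domain
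$R'$ with $z\in IR'$, and let $D$ be the cokernel of
$\Ext^0_R(R',\omega^\bullet)\to\Ext^0_R(R,\omega^\bullet)$. Then
$$
D_\fp^\vee=\ker\bigl(H^{\height\fp}_\fp(R_\fp)\longrightarrow
H^{\height\fp}_\fp(R'_\fp)\bigr),
$$
which is stable under Frobenius. This kernel is zero for $\fp\in W$, since parameter
ideals of $R_\fp$ are then tightly closed, and hence contracted from $R'_\fp$. By
Lemma~\ref{global}, some admissible $S_0$ kills all the $D_\fp^\vee$. Extend $S_0$ to a
chain with union $B$ as in Theorem~\ref{bigcm}.

Suppose that $z\notin IB$, and let $\fq$ be an associated prime of the submodule of
$B/IB$ generated by $z$. Then $z\notin IB_\fq$. The $x_j$ are part of a system of
parameters for $R_\fq$, so \eqref{unmixed} gives $\height\fq=h$. As $x_1,\dots,x_h$ is a
regular sequence on $B_\fq$, the natural map $B_\fq/IB_\fq\to H^h_\fq(B_\fq)$ is
injective. But the class $[z/x_1\cdots x_h]$ lies in $D_\fq^\vee$, so it vanishes in
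$H^h_\fq(B_\fq)$. This is a contradiction.

Hence $z\in IS_n$ for some $n$. For the last assertion, replace $S_n$ by the
normalization of its quotient by a minimal prime.
\end{proof}

\section{A computation of a flat cover}
\label{example}

Let $R=K[x,y,z,w]/(x^4+y^4+z^4+w^4)$, where $K$ is algebraically closed of
characteristic $p=4k+1$. The surface $X=\Proj R$ is a K3 surface, and $H^2(X,\cO_X)$ is
spanned by $\eta=[w^3/xyz]$.

Consider the expansion of $w^{3p}=(-1)^kw^3(x^4+y^4+z^4)^{3k}$. Every term other than
the one involving $(xyz)^{4k}$ is divisible by $x^p$, $y^p$ or $z^p$. Therefore
$$
w^{3p}=c\,(xyz)^{p-1}w^3+b_1x^p+b_2y^p+b_3z^p,
\qquad c=(-1)^k\frac{(3k)!}{(k!)^3}\ne0,
$$
where the $b_j$ are homogeneous of degree $2p$. In particular $F(\eta)=c\eta$.

The equations $\partial y=a$ and $\sigma=0$ of Proposition~\ref{torsor} now define the
graded ring $S$ generated over $R$ by elements $u_1,u_2,u_3$ of degree two, subject to
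\begin{gather*}
xu_1+yu_2+zu_3=w^3,\qquad u_1^p-c(yz)^{p-1}u_1=b_1,\\
u_2^p-c(xz)^{p-1}u_2=b_2,\qquad u_3^p-c(xy)^{p-1}u_3=b_3.
\end{gather*}
Given the first equation, the other three, multiplied by $x^p$, $y^p$ and $z^p$
respectively, add up to the identity displayed above. So after inverting $x$ we may
eliminate $u_1$ and discard its equation, and $S_x$ is free of rank $p^2$ over $R_x$. The
same holds for $y$ and $z$. Thus $\Proj S\to X$ is a flat cover of degree $p^2$. It is
\'etale where $xyz\ne0$, and it kills $H^2(X,\cO_X)$.

When $p\equiv3\bmod4$, a similar expansion gives $F(\eta)=0$, and the corresponding
equations are purely inseparable. Corollary~\ref{smooth} shows that $\eta$ is
nevertheless killed by a separable cover by a smooth surface. For the supersingular cubic
curve considered in \cite[\S3]{Si}, no separable cover kills the analogous class.

\end{document}
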